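# A linear bound for base point freeness of generalized theta series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective curve of genus $g\ge2$, and let $\mathcal L$ be the determinant bundle on the moduli space of semistable rank $r$ bundles on $X$ with fixed determinant. We prove that $|\mathcal L^k|$ is base point free for $k\ge\max(2,r/2)$. The best previous general bound was quadratic in $r$. We also treat varying determinant, which proves a conjecture of Popa from 2001. The method carries Iwamasa's recent division algebra argument for noncommutative rank over to the moduli stack of bundles. We further prove Beauville's conjecture that $|\mathcal L|$ is base point free on $SU_X(3)$ for every curve, and show that $|\mathcal L^k|$ has base points on $SU_X(r)$ whenever $r\ge6(k+1)^2$.

## 1. Introduction

Let $U_X(r,d)$ be the moduli space of semistable bundles of rank $r$ and degree $d$. Let $SU_X(r,d)$ be a fibre of the determinant map, written $SU_X(r)$ for trivial determinant.

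Write $d/r=d_0/r_0$ in lowest terms, and fix a bundle $N$ of rank $r_0$ and degree $r_0(g-1)-d_0$. It defines a theta class $\Theta_N$ on $U_X(r,d)$, which restricts to the ample generator $\mathcal L$ of $\operatorname{Pic}SU_X(r,d)$. We use the following result of Drezet and Narasimhan [DN].

**(DN)** A bundle $G$ of rank $kr_0$ and degree $k\deg N$ defines a section of $\mathcal L^k$ with zero set $\{E: H^0(E\otimes G)\neq0\}$. If $\det G\cong(\det N)^k$, the same holds for $k\Theta_N$ on $U_X(r,d)$.

### Previous results

Faltings [Fa] showed that these sections have no common zero for suitably large $k$, and Le Potier [LP] gave a bound depending on $r$ and $g$. Popa [Po1] proved that $k\ge(r+1)^2/4$ suffices. Popa and Roth [PR] improved this to $k\ge\lfloor r^2/4\rfloor$ on $SU_X(r)$. Better bounds are known in special degrees, such as $d\equiv\pm1\pmod r$ [Po1, BV].

Popa conjectured that $|k\Theta_N|$ is base point free on $U_X(r,0)$ for $k\ge r+1$ [Po1, Conjecture 5.5]. This was known for $r\le5$ [PR]. He also proposed the bound $k\geq r-1$ on $SU_X(r)$; see [Po1, §5] and [Po3, §7.5].

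For $k=1$, Raynaud [Ra] proved that $|\mathcal L|$ is base point free on $SU_X(2)$, and on $SU_X(3)$ if $g=2$ or $X$ is general. Beauville proved the rank three statement for $g=3$ [Be2] and conjectured it for all curves [Be1, §6].

In the other direction, $|\mathcal L|$ has base points on $SU_X(g+2)$, and on $SU_X(4)$ if $X$ is hyperelliptic [Pa]. Hein [He] found base points of $|k\Theta_N|$ once $r$ exceeds a polynomial of degree $k$ in $g$.

### New results

**Theorem A.** *Let $k\ge2$, and let $d$ be arbitrary.*

1. *If $k\ge r/2$, then $|\mathcal L^k|$ is base point free on $SU_X(r,d)$.*
2. *If $k>r/2$, then $|k\Theta_N|$ is base point free on $U_X(r,d)$.*

Together with Raynaud's rank two theorem, this proves both of Popa's bounds, and improves them by a factor of about two. Theorem A follows from a statement about arbitrary bundles. Write $\chi(F,S)=\chi(F^*\otimes S)$.

**Theorem B.** *Let $E$ be any vector bundle of rank $r$, let $\Lambda$ be a line bundle, and suppose $k=\gcd(n,\deg\Lambda)\ge2$. Assume either that $2k>r$, or that $2k=r$ and $\Lambda$ is general of its degree. Then a general bundle $F$ of rank $n$ and determinant $\Lambda$ satisfies*
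$$\dim\operatorname{Hom}(F,E)=\max_{S\subseteq E}\chi(F,S),$$
*where $S$ runs over all subbundles, including $0$ and $E$.*

**Theorem C.** *On every curve $X$, the series $|\mathcal L|$ is base point free on $SU_X(3)$.*

**Theorem D.** *On every curve $X$, the series $|\mathcal L^k|$ has base points on $SU_X(r)$ whenever $r\ge6(k+1)^2$.*

Let $\kappa_X(r)$ be the least positive integer such that $|\mathcal L^k|$ is base point free on $SU_X(r)$ for all $k\ge\kappa_X(r)$. Then
$$\lfloor\sqrt{r/6}\rfloor\le\kappa_X(r)\le\lceil r/2\rceil .$$
Moreover $\kappa_X(3)=1$, and the bound $\kappa_X(4)\le2$ is sharp. We do not determine the true order of growth of $\kappa_X(r)$.

### Method

Iwamasa [Iw] bounds the blow-up size for noncommutative rank by showing that a certain operator on a division algebra is zero. One description shows that the operator is a sum of few two-sided multiplications. Another shows that its image has small dimension over the centre. A nonzero operator cannot have both properties.

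We apply this idea to the division algebra that obstructs the existence of a Poincaré bundle. Our operator measures how homomorphisms $F\to E$ move when $F$ is deformed at one point of $X$.

**Remark.** The arXiv version of [Po2] states that $|r\Theta_N|$ has base points on $U_X(r,0)$. This conflicts with Theorem A for $r\ge2$. That statement already fails for $r=2$, independently of this paper. By Raynaud's theorem, any $E\in U_X(2,0)$ has $H^0(E\otimes N\otimes\alpha^{\pm1})=0$ for general $\alpha\in\operatorname{Pic}^0X$. Now apply (DN) to $G=(N\otimes\alpha)\oplus(N\otimes\alpha^{-1})$.

**Notation.** We write $\omega$ for the canonical bundle and $F_x$ for the fibre of $F$ at $x$. A local coordinate $z$ at $x$ is used to trivialize $\omega_x$ and to define residues.

## 2. The division algebra

Fix $n$ and $\Lambda$, and put $k=\gcd(n,\deg\Lambda)$. Let $\mathcal M$ be the fibre over $\Lambda$ of the determinant map from the stack of rank $n$ bundles to the Picard scheme. It is smooth and irreducible, and $\mathcal M\times X$ carries a universal bundle $\mathcal F$.

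A vector bundle on an open substack of $\mathcal M$ has *weight* $w$ if each scalar $t\in\operatorname{Aut}F$ acts on its fibre at $F$ by $t^w$.

The next lemma goes back to [DN]; see also [Ho]. It plays the role of the regularity lemma for noncommutative rank [IQS].

**Lemma 2.1.** *The weight of a line bundle on a dense open substack of $\mathcal M$ is divisible by $k$. Hence a vector bundle of weight $\pm1$ on such a substack has rank divisible by $k$.*

*Proof.* Choose $F_0$ of rank $n/k$ with $(\det F_0)^k\cong\Lambda$. Since $\mathcal M$ is smooth, the line bundle extends over a neighbourhood of $F_0^{\oplus k}$: take a coherent extension and pass to its double dual. The group $GL_k\subseteq\operatorname{Aut}(F_0^{\oplus k})$ acts on the fibre by a power of the determinant. So the weight, which is locally constant, is divisible by $k$. For the second statement, take the top exterior power. ∎

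The stable locus of $\mathcal M$ is a $\mathbb G_m$-gerbe over a variety. Let $K$ be the function field of this variety, and let $\mathcal G\to\operatorname{Spec}K$ be the generic fibre of the gerbe. We recall three standard facts [Ho, Li].

- Vector bundles on $\mathcal G$, and morphisms between them, extend to dense open substacks of $\mathcal M$. Ranks of morphisms can therefore be computed at a general bundle $F$.
- Bundles of weight $0$ on $\mathcal G$ are the same as finite-dimensional $K$-vector spaces.
- Every bundle of weight $-1$ on $\mathcal G$ is a direct sum of copies of one bundle $P$, and $D=\operatorname{End}P$ is a central division algebra over $K$.

If $V$ and $W$ have weight $-1$, then $\operatorname{Hom}(V,W)$ is the $K$-vector space corresponding to the weight $0$ bundle $V^*\otimes W$. Lemma 2.1 therefore gives
$$\dim_KD=(\operatorname{rk}P)^2\ge k^2 .$$

The following is Iwamasa's inequality [Iw, Lemma 2.5] in the form we need. We include his proof.

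**Lemma 2.2.** *Let $\mathcal H,V,W$ be bundles of weight $-1$ on $\mathcal G$. Let $u_i:\mathcal H\to V$ and $w_i:V\to W$ be morphisms, for $1\le i\le s$. If the $K$-linear map*
$$\Phi:\operatorname{End}V\to\operatorname{Hom}(\mathcal H,W),\qquad \Phi(q)=\sum_{i=1}^s w_i\,q\,u_i,$$
*is nonzero, then $s\cdot\operatorname{rk}_K\Phi\ge k^2$.*

*Proof.* Write all morphisms as matrices over $D$. Restricting to one entry of $q$ and one entry of $\Phi(q)$, we obtain a nonzero map
$$\Phi_0:D\to D,\qquad \Phi_0(q)=\sum_{i=1}^s a_iqb_i,$$
with $\operatorname{rk}_K\Phi_0\le\operatorname{rk}_K\Phi$. After decreasing $s$, we may assume that the $b_i$ are linearly independent over $K$ and that $a_1\ne0$.

The vectors $(cb_1,\dots,cb_s)$, for $c\in D$, span $D^s$ as a right $D$-space. Otherwise some nonzero tuple $(a_i')$ would satisfy $\sum a_i'cb_i=0$ for all $c$. This is impossible because $D\otimes_KD^{\rm op}\cong\operatorname{End}_KD$.

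Choosing a basis among these vectors, we find $c_j,t_j\in D$, for $1\le j\le s$, with $\sum_jc_jb_it_j=\delta_{i1}$. Then
$$\sum_{j=1}^s\Phi_0(qc_j)\,t_j=a_1q .$$
The right side is a bijective function of $q$. Hence $\dim_KD\le s\cdot\operatorname{rk}_K\Phi_0$. ∎

## 3. Proof of Theorems A and B

Assume the hypotheses of Theorem B. Every subbundle $S\subseteq E$ satisfies $\dim\operatorname{Hom}(F,E)\ge\chi(F,S)$, so it suffices to find one giving equality.

### 3.1. Two subbundles

Put
$$H=\operatorname{Hom}(F,E),\qquad H'=\operatorname{Hom}(E,F\otimes\omega)=\operatorname{Ext}^1(F,E)^* .$$
Let $S=S_F$ be the smallest subbundle of $E$ containing the images of all $\phi\in H$. Let $R=R_F$ be the common kernel of all $\psi\in H'$. Put $s=\operatorname{rk}S$.

Choose a dense open substack $\mathcal U$ of the stable locus with the following properties.

- The spaces $H$ and $H'$ form vector bundles $\mathcal H$ and $\mathcal H'$ on $\mathcal U$, compatibly with base change. Their weights are $-1$ and $1$.
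- The $S_F$ and $R_F$ form subbundles $\mathcal S$ and $\mathcal R$ of the pullback of $E$ to $\mathcal U\times X$.

We use the following form of Serre duality. For a bundle $B$ and $m\in\operatorname{Hom}(F_x,B_x)$,

$$m\text{ is the residue of a map }F\to B(x)\iff \operatorname{tr}(\psi_xm)=0\ \text{ for all }\psi\in\operatorname{Hom}(B,F\otimes\omega).\tag{1}$$

Let $F\in\mathcal U$ and $x\in X$, and let $p\in\operatorname{End}F_x$ be traceless. Trivialize $F$ near $x$. The *Hecke deformation* $F_\epsilon$, where $\epsilon^2=0$, equals $F[\epsilon]$ away from $x$ and $(1-\epsilon p/z)F[\epsilon]$ near $x$. Its determinant is constant, so it is a tangent vector to $\mathcal U$. Let
$$\theta_p\in\operatorname{Hom}(S,E/S)$$
be the derivative of $F\mapsto S_F$ in this direction. It depends linearly on $p$.

**Lemma 3.1.** *For every $\phi\in H$ there is a map $\phi':F\to E(x)$ with residue $\phi_xp$. Every such map satisfies $\phi'\equiv\theta_p\phi\pmod S$.*

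*Proof.* The homomorphisms $F_\epsilon\to E[\epsilon]$ are exactly the expressions $\phi+\epsilon\phi'$ with $\phi\in H$ and $\phi'$ as in the statement. Since $\mathcal H$ commutes with base change, every $\phi$ extends to such a homomorphism. For the same reason, every extension takes values in the pullback of $\mathcal S$, which is
$$\{v+\epsilon v' : v\in S,\ v'\equiv\theta_pv \bmod S\}.$$
This gives the congruence. ∎

**Lemma 3.2.** *We have $\psi\phi=0$ for all $\phi\in H$ and $\psi\in H'$. Equivalently, $S\subseteq R$.*

*Proof.* By Lemma 3.1 and (1), $\operatorname{tr}(\psi_x\phi_xp)=0$ for all traceless $p$. Hence $\psi_x\phi_x$ is a scalar $\beta_x(\phi,\psi)$.

Suppose first that $2k>r$. For fixed $x$, the pairing $\beta_x$ is a morphism $\mathcal H\to\mathcal H'^*$ of bundles of weight $-1$. If it is nonzero, its generic rank is at least $k$, by Lemma 2.1. The composite
$$H\otimes F_x\to E_x\to H'^*\otimes F_x$$
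equals $\beta_x\otimes\mathrm{id}$, so for general $F$ it would have rank at least $kn\ge2k>r$. This is impossible, so $\beta_x=0$.

Suppose next that $\Lambda$ is general. We may then take $\mathcal U$ inside the open locus where $\dim H$ is minimal among all bundles of the given rank and degree. There $\phi$ extends along every first-order deformation of $F$. So we may also use $p=\mathrm{id}$, which gives $\beta_x=0$. ∎

### 3.2. The key estimate

**Proposition 3.3.** *Suppose that $\operatorname{Ext}^1(F,S_F)\ne0$ for $F\in\mathcal U$. Then $s\ge k$. If moreover $S_F$ is independent of $F$, then $s\ge k^2$.*

*Proof.* Let $x\ne y$ be points of $X$. By Lemma 3.2 and (1), every $m\in\operatorname{Hom}(F_x,S_x)$ is the residue of some $\tilde m:F\to E(x)$. This map is unique up to $H=\operatorname{Hom}(F,S)$. So there is a well-defined linear map
$$\Gamma:F_x^*\otimes S_x\to F_y^*\otimes(E/S)_y,\qquad \Gamma(m)=\tilde m_y\bmod S_y .$$
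As $F$ varies, these maps form a morphism of vector bundles on $\mathcal U$.

Fix one $F\in\mathcal U$. Choose $x$ such that $H\otimes F_x\to S_x$ is onto and some element of $\operatorname{Hom}(S,F\otimes\omega)$ is nonzero at $x$. By (1), some $m$ is not the residue of a map $F\to S(x)$. Then $\tilde m$ does not take values in $S(x)$, so $\Gamma(m)\neq0$ for a suitable $y$.

Fix these points $x$ and $y$. By openness, $H\otimes F_x\to S_x$ is onto and $\Gamma\ne0$ for general $F$.

Now work over $\mathcal G$, with $V=\mathcal F_x^*$ and $W=\mathcal F_y^*$. The bundles $\mathcal S_x$ and $E_y/\mathcal S_y$ have weight $0$, so they are $K$-vector spaces. Choose a basis $e_1,\dots,e_s$ of the first, and a linear form $\lambda$ on the second with $\lambda\Gamma\ne0$. Define $u_i:\mathcal H\to V$ and $w_i:V\to W$ by
$$\phi_x=\sum_i u_i(\phi)\otimes e_i,\qquad w_i(v)=\lambda\Gamma(v\otimes e_i).$$
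Let $\Phi(q)=\sum_i w_iqu_i$, as in Lemma 2.2. We compute its rank at a general $F$.

The $u_i$ are linearly independent, because $H\otimes F_x\to S_x$ is onto. The $w_i$ are not all zero. Hence $\sum w_i\otimes u_i\ne0$, and testing on endomorphisms $q$ of rank one shows that $\Phi\ne0$.

For traceless $p\in\operatorname{End}F_x$, with transpose $p^t$, Lemma 3.1 gives
$$\Phi(p^t)(\phi)=\lambda\Gamma(\phi_xp)=\big(\lambda\circ(\theta_p)_y\big)\circ\phi_y .$$
The right side depends on $p$ only through $\lambda\circ(\theta_p)_y$, which lies in the $s$-dimensional space $S_y^*$. Traceless endomorphisms have codimension one, so $\operatorname{rk}\Phi\le s+1$.

Lemma 2.2 now gives $s(s+1)\ge k^2$, and hence $s\ge k$. If $S_F$ is constant, then every $\theta_p$ vanishes. In that case $\operatorname{rk}\Phi\le1$, and so $s\ge k^2$. ∎

### 3.3. The case $2k>r$

If $\operatorname{Ext}^1(F,S)=0$, then $\dim H=\chi(F,S)$ and we are done.

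If $\operatorname{Hom}(F,E/R)=0$, then
$$\dim H'=\dim\operatorname{Hom}(E/R,F\otimes\omega)=-\chi(F,E/R).$$
Hence $\dim H=\chi(F,E)+\dim H'=\chi(F,R)$, and we are again done.

So suppose that both groups are nonzero on $\mathcal U$. Consider the duality
$$(F,E)\mapsto(F^*\otimes\omega^{-1},\,E^*).\tag{2}$$
It preserves $n$, $k$ and the hypotheses of Theorem B. It exchanges $H$ and $H'$, replaces $S$ by $(E/R)^*$, and replaces $\operatorname{Ext}^1(F,S)$ by $\operatorname{Hom}(F,E/R)^*$. Applying Proposition 3.3 on both sides gives
$$\operatorname{rk}S\ge k,\qquad \operatorname{rk}(E/R)\ge k .$$
Since $S\subseteq R$, we obtain $r\ge2k$. This proves Theorem B when $2k>r$.

### 3.4. The case $2k=r$

The only remaining possibility is that $S=R$ has rank $k$ and $\operatorname{Ext}^1(F,S)\neq0$. We show that $S_F$ is then independent of $F$. Proposition 3.3 will give $k\ge k^2$, a contradiction.

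For all but finitely many $x$, both maps
$$H\otimes F_x\to S_x,\qquad H'\otimes F_x^*\to(E/S)_x^*$$
are onto for general $F$. Fix such a point $x$, and let $F$ be general.

*Step 1: for general $a\in F_x$, the space $Ha=\{\phi_x(a):\phi\in H\}$ equals $S_x$.*

Suppose that its dimension is $\rho<k$. The Plücker coordinates of $Ha$ are forms of degree $\rho$ in $a$. Removing their common factor leaves forms of some degree $m\le\rho$, unique up to a common scalar. They define a line in $\bigwedge^\rho S_x\otimes\operatorname{Sym}^mF_x^*$.

These lines form a line bundle of weight $-m$ on a dense open substack. Since $m<k$, Lemma 2.1 forces $m=0$. Thus $Ha$ does not depend on the general vector $a$, so it equals $S_x$. This contradicts $\rho<k$.

Dually, for general $b\in F_x^*$, the forms $b\psi_x$ with $\psi\in H'$ span $(E/S)_x^*$.

*Step 2: $(\theta_p)_x=0$ for all traceless $p\in\operatorname{End}F_x$.*

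By linearity we may take $p=a\otimes b$, where $(a,b)$ is general subject to $b(a)=0$. Then $p^2=0$. Replacing $F$ near $x$ by $(1-tp/z)F$ gives a one-parameter family $F_t$, which lies in $\mathcal U$ for small $t$.

Every $\phi\in H$ extends to a family of homomorphisms $\phi+t\phi'+t^2\phi''+\cdots$. Comparing coefficients of $t$ and $t^2$ shows that
$$\eta:=\phi'-\phi p/z\qquad\text{and}\qquad \phi''-\phi'p/z=\phi''-\eta p/z$$
are regular at $x$. So $\phi''$ is a map $F\to E(x)$ with residue $\eta_xp$.

By (1), $b\psi_x\eta_x(a)=0$ for all $\psi\in H'$. By Step 1, this means that $\eta_x(a)\in S_x$. On the other hand, $\eta\equiv\phi'\equiv\theta_p\phi\pmod S$. Hence $(\theta_p)_x$ kills $Ha=S_x$.

*Step 3: $S_F$ is constant.*

Consider the moduli scheme of bundles with determinant $\Lambda$ and a compatible trivialization on the formal disc at $x$. The Lie algebra $\mathfrak{sl}_n((z))$ acts on this scheme by regluing. The resulting vector fields span all first-order deformations of the bundle with fixed determinant [FB, Ch. 18].

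The elements of $\mathfrak{sl}_n((z))$ that annihilate the map $F\mapsto(S_F)_x\in\operatorname{Gr}(k,E_x)$ form a Lie subalgebra. It contains $\mathfrak{sl}_n[[z]]$, which only changes the trivialization. By Step 2 it also contains $z^{-1}\mathfrak{sl}_n$. These two subspaces generate $\mathfrak{sl}_n((z))$, so $(S_F)_x$ is constant on $\mathcal U$.

This holds for all but finitely many $x$, so $S_F$ is constant. Theorem B is proved. ∎

### 3.5. Proof of Theorem A

Let $E$ be semistable of rank $r$ and degree $d$. Let $G$ have rank $kr_0$ and degree $k\deg N$, and put $F=G^*$. The rank and degree of $F$ have greatest common divisor $k$. Every nonzero subbundle $S\subseteq E$ satisfies
$$\chi(F,S)=kr_0\operatorname{rk}(S)\,\big(\mu(S)-\mu(E)\big)\le0,$$
where $\mu$ denotes slope.

For part 1, take $G$ general. For part 2, take $G$ general with determinant $(\det N)^k$. In both cases Theorem B gives $H^0(E\otimes G)=0$. By (DN), $E$ is not a base point. ∎

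## 4. Rank three: proof of Theorem C

For $k=1$ the division algebra is trivial. We instead compare Chern classes on the Jacobian, in the spirit of Raynaud's treatment of the general curve. A classical argument of Kronecker type then handles Jacobians with extra endomorphisms.

Let $E$ be semistable of rank $3$ and degree $0$, and put $J=\operatorname{Pic}^{1-g}X$. Let $c$ be the generic dimension of $\operatorname{Hom}(F,E)$ for $F\in J$. By (DN) it suffices to prove that $c=0$, so suppose $c>0$.

Define $H,H',S,R$ as in §3.1, on a dense open set $U\subseteq J$. Both $H$ and $H'$ have dimension $c$.

**Step 1: $c=1$.**

Every $\phi\in H$ extends along all first-order deformations of $F$. As in the last paragraph of the proof of Lemma 3.2, this gives $0\ne S\subseteq R\ne E$. So $S$ or $E/R$ has rank one. By the duality (2), we may assume that $S$ does.

By semistability, $m=\deg S-\deg F$ satisfies $0\le m\le g-1$. Consider the morphism
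$$U\times X^{(m)}\to J,\qquad (F,\Delta)\mapsto S_F(-\Delta).$$
Its image contains $U$. So for general $(F,\Delta)$, the bundle $F'=S_F(-\Delta)$ lies in $U$ and $h^0(\mathcal O(\Delta))=1$. Since $F'\subseteq S_F$, we have $S_{F'}=S_F$. Therefore $c=h^0(\mathcal O(\Delta))=1$.

**Step 2: a decomposition of $3\theta$.**

Choose an origin on $J$, and let $\theta$ be the principal polarization. Let $\mathcal F$ be a Poincaré bundle, normalized so that $\mathcal F_y\in\operatorname{Pic}^0J$ for $y\in X$. Let $\pi:J\times X\to J$ be the projection.

Represent $R\pi_*(\mathcal F^{-1}\otimes E)$ by a map $\partial:\mathcal K^0\to\mathcal K^1$ of vector bundles of equal rank. By Grothendieck–Riemann–Roch, $c_1(\mathcal K^1)-c_1(\mathcal K^0)=3\theta$.

The kernels of $\partial$ and $\partial^*$ are reflexive of rank one, hence invertible. Write them as
$$\mathcal A^{-1}=\pi_*(\mathcal F^{-1}\otimes E),\qquad \mathcal A'^{-1}=\pi_*(\mathcal F\otimes E^*\otimes\omega).$$
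The double dual of $\operatorname{coker}\partial$ is $\mathcal A'$. Hence
$$3\theta=c_1(\mathcal A)+c_1(\mathcal A')+[Z],\tag{3}$$
where $Z\ge0$ is the divisor of the torsion of $\operatorname{coker}\partial$.

**Step 3: $\mathcal A$ and $\mathcal A'$ are ample, and each has $h^0\ge2$.**

A fixed line bundle of degree at most $0$ receives no nonzero map from a general $F\in J$. So there are $F_1,F_2\in U$ with $S_{F_1}\ne S_{F_2}$.

Evaluation at $y\in X$ gives an element of $H^0(J,\mathcal A\otimes\mathcal F_y^{-1})\otimes E_y$. For general $y$, its values at $F_1$ and $F_2$ span different lines in $E_y$. Thus
$$h^0(\mathcal A\otimes\mathcal F_y^{-1})\ge2\quad\text{for general }y .$$

Let $Y$ be the identity component of the kernel of $\varphi_{\mathcal A}:J\to\operatorname{Pic}^0J$. An effective line bundle algebraically equivalent to $\mathcal A$ is trivial on $Y$ [BL, §3.3]. So $\mathcal F_y\otimes\mathcal F_{y'}^{-1}$ is trivial on $Y$ for general $y,y'$. These bundles generate $\operatorname{Pic}^0J$, which surjects onto $\operatorname{Pic}^0Y$. Hence $Y=0$.

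It follows that $\mathcal A$ is ample, and $h^0(\mathcal A)=h^0(\mathcal A\otimes\mathcal F_y^{-1})\ge2$. Since $c=1$, the same argument applies to $E^*$ and gives the claim for $\mathcal A'$.

**Step 4: $c_1(\mathcal A)=2\theta$.**

Put $A=\varphi_\theta^{-1}\varphi_{\mathcal A}\in\operatorname{End}J$. It acts on the tangent space of $J$ as a self-adjoint operator for the Hermitian form of $\theta$, and $\det A=h^0(\mathcal A)\ge2$. Effective divisors on $J$ have positive semidefinite forms. So (3) and Step 3 show that all eigenvalues of $A$ lie in $(0,3)$.

The eigenvalues of $B=A(3-A)$ then lie in $(0,9/4]$. On this interval
$$|t(t-1)(t-2)|\le45/64<1 .$$
Hence the powers of $B(B-1)(B-2)$ tend to zero. They preserve the period lattice, so they are eventually zero. A nilpotent self-adjoint operator vanishes, and $B$ is invertible on the tangent space. Therefore $(B-1)(B-2)=0$, that is, $B-1$ is idempotent.

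A self-adjoint idempotent of $\operatorname{End}J$ other than $0$ and $1$ would split $(J,\theta)$ as a polarized product. This is impossible because the theta divisor of a Jacobian is irreducible. So $B=1$ or $B=2$.

If $B=1$, then $A$ is an automorphism of $J$, contradicting $\det A\ge2$. If $B=2$, then $(A-1)(A-2)=0$, so $A-1$ is a self-adjoint idempotent. Hence $A=1$ or $A=2$, and $\det A\geq 2$ forces $A=2$.

In the same way, $c_1(\mathcal A')=2\theta$. Then (3) gives $[Z]=-\theta$, which is absurd. ∎

## 5. Base points: proof of Theorem D

We turn a matrix pencil into a bundle on $X$. The pencil is a variant of the Cayley–Hamilton example of Derksen and Makam [DM].

**Lemma 5.1.** *Let $m=2(k+1)^2$. There are complex $m\times m$ matrices $C_0,C_1,C_2$ such that*
$$C(T_1,T_2)=C_0\otimes1+C_1\otimes T_1+C_2\otimes T_2$$
*is singular for all $k\times k$ matrices $T_1,T_2$, and invertible for general matrices of size $k+1$.*

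*Proof.* Take vector unknowns $v_{ij},w_{ij}$ for $0\le i,j\le k$, and put $w_{k+1,j}=0$. Let $C$ be the matrix of the $m$ equations
$$v_{i,j+1}=T_2v_{ij}\ \ (j<k),\qquad w_{ij}=v_{ij}+T_1w_{i+1,j},\qquad w_{0j}=0 .$$
Its kernel is identified with the set of tuples $(v_{i0})$ such that
$$\sum_{i=0}^kT_1^iT_2^jv_{i0}=0\qquad(0\le j\le k).$$

In size $k$, let $\sum\gamma_it^i$ be the characteristic polynomial of $T_1$. Then $v_{i0}=\gamma_iv$ is a solution for every vector $v$.

In size $k+1$, take invertible matrices with $T_1T_2=\zeta T_2T_1$, where $\zeta$ is a primitive $(k+1)$-th root of unity. The equations become $\sum_i\zeta^{ij}T_1^iv_{i0}=0$. By Vandermonde, they have only the zero solution. ∎

Choose distinct points $x_1,x_2,y_0,y_1,y_2$ of $X$. Call a bundle $G$ of slope $g-1$ *admissible* if $H^0(G)=0$ and $H^0(G(y_j-x_i))=0$ for all $i,j$. This is an open condition. It is nonempty in every rank, since it holds for sums of general line bundles.

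For admissible $G$, the evaluation maps $e_{ij}:H^0(G(y_j))\to G_{x_i}$ are isomorphisms. Put
$$T_j(G)=e_{10}\,e_{20}^{-1}\,e_{2j}\,e_{1j}^{-1}\in\operatorname{End}G_{x_1}\qquad(j=1,2).$$

**Lemma 5.2.** *The five points can be chosen so that, in every rank $n$, the pairs $(T_1(G),T_2(G))$, written in bases of $G_{x_1}$, are Zariski dense among pairs of $n\times n$ matrices.*

*Proof.* First let $n=1$. Then $T_1$ and $T_2$ are nonzero rational functions on $\operatorname{Pic}^{g-1}X$. The function $T_j$ vanishes along the irreducible divisor $\Theta_{y_j}$, where
$$\Theta_y=\{L:h^0(L(y-x_2))>0\}.$$
Indeed, $e_{2j}$ vanishes along this divisor, while $e_{20}$ and $e_{1j}$ vanish along different translates of the theta divisor. In particular $T_1$ is nonconstant.

Fix all the points except $y_2$. A general $L$ lies on $\Theta_y$ for $g\ge2$ distinct points $y$, namely the points of the unique divisor in $|\omega\otimes L^{-1}(x_2)|$. These points differ from the four fixed ones. The level set of $T_1$ through $L$ is smooth at $L$, so it contains at most one of these divisors $\Theta_y$.

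We may therefore choose $y_2$ so that $T_1$ is nonconstant on $\Theta_{y_2}$. Since $T_2$ vanishes on that divisor, $T_1$ and $T_2$ are algebraically independent. So the differential $(dT_1,dT_2):H^1(\mathcal O_X)\to\mathbb C^2$ is onto at some admissible $L$.

For arbitrary $n$, take a versal deformation of $L^{\oplus n}$ and trivialize its fibre at $x_1$. The base is smooth, with tangent space $H^1(\mathcal O_X)\otimes M_n(\mathbb C)$. Both $T_j$ are scalar at the origin. Hence their differentials there are $GL_n$-equivariant and do not depend on how the trivialization is extended from the origin.

For diagonal $p$, compatibility with direct sums shows that the differential sends
$$\xi\otimes p\ \mapsto\ \big(dT_1(\xi)\,p,\ dT_2(\xi)\,p\big).$$
By equivariance and linearity, this holds for all $p$. So the differential is onto. ∎

*Proof of Theorem D.* Let $E\subset\bigoplus_{j=0}^2\mathcal O(y_j)^{\oplus m}$ be the sheaf of triples $(f_0,f_1,f_2)$ such that
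$$f_0(x_1)=f_1(x_1)=f_2(x_1),\qquad \sum_jC_jf_j(x_2)=0 .$$
The map $(C_0,C_1,C_2):\mathbb C^{3m}\to\mathbb C^m$ is onto, because $C(T_1,T_2)$ is sometimes invertible. So $E$ has rank $3m$ and degree $3m-2m-m=0$.

For admissible $G$, a section of $E\otimes G$ is determined by the common value of its three components at $x_1$. The condition at $x_2$ then gives
$$H^0(E\otimes G)\cong\ker C\big(T_1(G),T_2(G)\big).$$

By Lemmas 5.1 and 5.2, this space vanishes for some $G$ of rank $k+1$. Hence $E$ is semistable: a subbundle $S$ of positive degree would have $\chi(S\otimes G)>0$.

In rank $k$, the space is nonzero for every admissible $G$. By semicontinuity, it is nonzero for every $G$ of rank $k$ and slope $g-1$.

Now let $r\ge3m=6(k+1)^2$. Twist $E\oplus\mathcal O^{\oplus(r-3m)}$ by a line bundle of degree $0$ to make its determinant trivial. All the sections of $\mathcal L^k$ described in (DN) vanish at the resulting point of $SU_X(r)$. By the strange duality theorem [MO, Bel], these sections span $H^0(SU_X(r),\mathcal L^k)$. So this point is a base point. ∎

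## References

- [Be1] A. Beauville, *Vector bundles on curves and theta functions*, Adv. Stud. Pure Math. 45 (2006), 145–156.
- [Be2] A. Beauville, *Vector bundles and theta functions on curves of genus 2 and 3*, Amer. J. Math. 128 (2006).
- [Bel] P. Belkale, *Strange duality and the Hitchin/WZW connection*, J. Differential Geom. 82 (2009).
- [BL] C. Birkenhake and H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.
- [BV] S. Brivio and A. Verra, *On the theta divisor of SU(r,1)*, Nagoya Math. J. 165 (2002).
- [DM] H. Derksen and V. Makam, *Polynomial degree bounds for matrix semi-invariants*, Adv. Math. 310 (2017), 44–63.
- [DN] J.-M. Drezet and M. S. Narasimhan, *Groupe de Picard des variétés de modules de fibrés semi-stables sur les courbes algébriques*, Invent. Math. 97 (1989).
- [Fa] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).
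- [FB] E. Frenkel and D. Ben-Zvi, *Vertex Algebras and Algebraic Curves*, 2nd ed., AMS, 2004.
- [He] G. Hein, *Raynaud vector bundles*, arXiv:0706.3970.
- [Ho] N. Hoffmann, *Rationality and Poincaré families for vector bundles with extra structure on a curve*, Int. Math. Res. Not. (2007).
- [IQS] G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity 26 (2017), 717–763.
- [Iw] Y. Iwamasa, *Blow-up size for the noncommutative rank of linear symbolic matrices with low-rank coefficients*, arXiv:2611.31963.
- [LP] J. Le Potier, *Module des fibrés semi-stables et fonctions thêta*, in Moduli of Vector Bundles, Dekker, 1996.
- [Li] M. Lieblich, *Twisted sheaves and the period-index problem*, Compos. Math. 144 (2008).
- [MO] A. Marian and D. Oprea, *The level-rank duality for non-abelian theta functions*, Invent. Math. 168 (2007).
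- [Pa] C. Pauly, *On the base locus of the linear system of generalized theta functions*, arXiv:0707.3364.
- [Po1] M. Popa, *Dimension estimates for Hilbert schemes and effective base point freeness on moduli spaces of vector bundles on curves*, Duke Math. J. 107 (2001), 469–495.
- [Po2] M. Popa, *Verlinde bundles and generalized theta linear series*, arXiv:math/0002017.
- [Po3] M. Popa, *Generalized theta linear series on moduli spaces of vector bundles on curves*, arXiv:0712.3192.
- [PR] M. Popa and M. Roth, *Stable maps and Quot schemes*, Invent. Math. 152 (2003).
- [Ra] M. Raynaud, *Sections des fibrés vectoriels sur une courbe*, Bull. Soc. Math. France 110 (1982), 103–125.
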